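# Small denominators of the Anderson model and long-time localization under weak interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perturbation theory around an Anderson insulator divides by linear combinations of its eigenvalues. These are not monotone in the potential. We prove that they are polynomially unlikely to be small, in every dimension and at every disorder. We deduce that a completely localized Anderson model with fixed hopping stays localized for times $|U|^{-n}$, for every $n$, when a fermionic interaction or a cubic nonlinearity of strength $U$ is added. We also prove that the local eigenvalue statistics at distinct energies are independent in every dimension.

## 1. Introduction

In an Anderson insulator every eigenmode is localized and its occupation is conserved. Whether this survives a weak interaction is a central question for lattice fermions [6] and for the discrete nonlinear Schrödinger equation [14]. It is expected to survive at least to all orders in the coupling constant $U$. The obstacle to a proof is the family of denominators
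$$c_1E_{j_1}+\dots+c_kE_{j_k},\qquad c_1+\dots+c_k=0, \tag{1}$$
formed from eigenvalues of the Anderson model. Because the coefficients sum to zero, (1) is unchanged by a constant shift of the potential. Monotone spectral averaging therefore says nothing about it.

In this paper we bound the probability that (1) is small, for arbitrary coefficients and without any assumption on the dimension, the energy or the strength of the disorder. From this we obtain localization up to times $|U|^{-n}$ for both interacting models. The hopping is fixed throughout, and $U$ is the only small parameter.

A second result is a Wegner estimate at two energies. It implies that the Poisson processes which describe the spectrum near distinct energies are independent.

We now describe what was known. The estimates of Wegner and Minami [20] concern eigenvalues in a single interval. Aizenman and Warzel [3] showed that the natural product bound for several intervals is false, and proved a version for eigenfunctions with sufficiently distinct profiles. Fishman, Krivolapov and Soffer [13] developed the perturbation series for the nonlinear equation on $\mathbb Z$ under a conjecture on the denominators (1). Klopp [15] proved independence of the local statistics at $E\neq E'$ for $d=1$, and for general $d$ when $|E-E'|>2d$. He left the remaining case open.

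Long-time localization for the nonlinear equation was proved by Wang and Zhang [22] and improved by Cong, Shi and Zhang [7]. These works expand around the atomic limit, where the denominators are sums of independent variables. The time they reach is governed by the hopping and does not diverge as $U\to0$ at fixed hopping. Liu and Wang [19] constructed special quasi-periodic solutions on $\mathbb Z$ at arbitrary disorder.

The closest result is due to De Roeck, Huveneers and Prośniak [9]. They proved persistence of localization to all orders, at fixed hopping, for a Klein–Gordon chain. There the frequencies are square roots of eigenvalues, so a shift of the potential does move the denominators. This mechanism is absent for (1). To the best of our knowledge, no result to all orders at fixed hopping was available for the two models treated here.

The main tool comes from Elgart, Tautenhahn and Veselić [12]. They observed that a corner element of the one-dimensional Green function is an inverse determinant. This determinant is a polynomial in a coupling constant, and it can be averaged once its leading coefficient is known. Neither the other coefficients nor any monotonicity matter. We apply this idea to the gradient $\sum_ic_i\psi_{j_i}(x)^2$ of (1). When the eigenfunctions are expressed through Cauchy data, the gradient becomes a polynomial in the potential. One of its coefficients is a signed sum of squares of such determinants, or of their higher-dimensional analogues, at $k$ different energies. These squares cannot cancel.

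Other ingredients also have precedents. Comparison of eigenvalue gradients is used in [3, 15], and a qualitative counterpart of Proposition 4.2 for Dirichlet Laplacians is in [21]. Weighing the entropy of Cauchy data against independent constraints is familiar from discrete unique continuation [10]. Lemma 4.1 rests on the cone property used in [18]. The normal form in Section 5 is Birkhoff's.

## 2. Model and results

Let $d\ge1$. We write $|x|$ for the maximum norm on $\mathbb Z^d$ and $x\sim y$ for nearest neighbours. Put $B_r(o)=\{x:|x-o|\le r\}$ and $B_r=B_r(0)$. The Anderson model is
$$(h\psi)(x)=-\sum_{y\sim x}\psi(y)+V(x)\psi(x).$$
The $V(x)$ are i.i.d. with a bounded density $\rho$ supported in $[-M,M]$.

For finite $\Lambda\subset\mathbb Z^d$, let $h_\Lambda$ be the restriction of $h$ to $\ell^2(\Lambda)$, and let $G_\Lambda(z;x,y)$ be the kernel of $(h_\Lambda-z)^{-1}$. The eigenvalues $E_j$ of $h_\Lambda$ lie in $[-K,K]$, where $K=M+2d$. The eigenfunctions $\psi_j$ are taken real and normalized, and are extended by zero. Minami's estimate [20] gives
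$$\mathbb P\{|E_i-E_j|\le\gamma\text{ for some }i\ne j\}\le C|\Lambda|^2\gamma . \tag{2}$$
In particular, the spectrum is almost surely simple. Constants may depend on $d$, $\rho$ and the parameters fixed at the start of each statement.

**Theorem 2.1.** *Let $c_1,\dots,c_k$ be nonzero real numbers. There are $\alpha,C,L_0>0$ such that for every cube $\Lambda$ of side at least $L_0$, every $t\in\mathbb R$ and every $\varepsilon>0$,*
$$\mathbb P\Big\{\Big|\sum_{i=1}^kc_iE_{j_i}-t\Big|\le\varepsilon\text{ for some pairwise distinct }j_1,\dots,j_k\Big\}\le C|\Lambda|\,\varepsilon^{\alpha}.$$

For the dynamical results we assume that the linear model is completely localized. This means that there are $A,\mu>0$ such that for all cubes $\Lambda$ and all $x,y\in\Lambda$,
$$\mathbb E\sum_j|\psi_j(x)\psi_j(y)|\le Ae^{-\mu|x-y|}. \tag{Loc}$$

The first interacting model consists of fermions $a_x,a_x^*$ on $\mathbb Z^d$, with $N_x=a_x^*a_x$ and
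$$H=\sum_{x,y}h(x,y)a_x^*a_y+U\sum_{\{x,y\}:\,x\sim y}N_xN_y .$$
We write $F(t)$ for the Heisenberg evolution of $F$ in the CAR algebra, and $N_Q=\sum_{x\in Q}N_x$.

**Theorem 2.2.** *Assume (Loc) and let $n\in\mathbb N$. There are $\alpha,C>0$ such that for $0<|U|\le1$ and every cube $Q$ of side $R$,*
$$\mathbb E\sup_{|t|\le|U|^{-n}}\|N_Q(t)-N_Q\|\le C\big(R^{d-1}+|U|^\alpha R^d\big).$$

The second model is the equation
$$i\dot q=hq+U|q|^2q,\qquad q(0)=q_0 . \tag{3}$$
Its flow on $\ell^2(\mathbb Z^d)$ is global and preserves the norm.

**Theorem 2.3.** *Assume (Loc) and let $n\in\mathbb N$. There are $\alpha,C>0$ such that for $0<|U|\le1$, $\|q_0\|\le1$ and $1\le R\le|U|^{-\alpha}$,*
$$\mathbb E\sup_{|t|\le|U|^{-n}}\|1_{|x|>3R}\,q(t)\|\le\|1_{|x|>R}\,q_0\|+C\big(e^{-R/C}+|U|^\alpha\big).$$

The last two statements concern the linear model at several energies.

**Theorem 2.4.** *Let $E\ne E'$. There is $C$ such that for every finite $\Lambda\subset\mathbb Z^d$ and $0<\varepsilon\le1$,*
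$$\mathbb P\{\operatorname{dist}(E,\sigma(h_\Lambda))\le\varepsilon,\ \operatorname{dist}(E',\sigma(h_\Lambda))\le\varepsilon\}\le C|\Lambda|^4\varepsilon^{1+1/(64d)} .$$

Call an energy $E$ *regular* if it satisfies the two hypotheses of Minami's theorem [20]. First, the integrated density of states has a positive derivative $\varrho(E)$ at $E$. Second, for some $s\in(0,1)$, $\mathbb E|G_\Lambda(z;x,y)|^s$ decays exponentially in $|x-y|$, uniformly in boxes $\Lambda$ and in nonreal $z$ near $E$.

**Corollary 2.5.** *Let $E^{(1)},\dots,E^{(m)}$ be distinct regular energies. As the cube $\Lambda$ increases to $\mathbb Z^d$, the point processes $\sum_j\delta_{|\Lambda|(E_j-E^{(i)})}$, $1\le i\le m$, converge jointly to independent Poisson processes with intensities $\varrho(E^{(i)})$.*

Theorem 2.1 is proved in Sections 3 and 4, and Theorems 2.2 and 2.3 in Section 5. The last two statements are proved in Section 6.

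**Remark 2.6.**

(i) Condition (Loc) holds for $d=1$ at every disorder [16], and in every dimension at large disorder [1, 4]. In these cases Theorems 2.2 and 2.3 are unconditional.

(ii) Theorem 2.2 is a bound in operator norm, so it covers all initial states, at any density and temperature. The term $R^{d-1}$ is already present for $U=0$. A direct use of Duhamel's formula reaches only times $|t|\ll|U|^{-1}$.

(iii) The exponent $\alpha$ is very small and deteriorates with $k$ and $n$. We do not prove that the combinations (1) have bounded densities. We make no claim about infinite times at fixed $U$.

## 3. Averaging along the Cauchy problem

We begin with a variant of [12, Lemma 3.1], in which any coefficient may play the role of the leading one. For a polynomial $f$, let $\|f\|$ be the largest modulus of its coefficients.

**Lemma 3.1.** *There is $C_0=C_0(\rho)$ with the following property. Let $f\neq0$ be a complex polynomial in $p$ of the variables $V(x)$, of degree at most two in each. Then for all $\tau>0$,*
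$$\mathbb P\{|f|\le\tau\}\le C_0^{\,p}\,(\tau/\|f\|)^{1/4}.$$

*Proof.* Let $|v|\le M$ and $z\in\mathbb C$. If $|z|>2M+1$, then $|v-z|\ge(1+|z|)/2$. Otherwise $|v-z|\ge(1+|z|)\,|v-\operatorname{Re}z|/(2M+2)$. Hence there is $C_0\ge1$ such that
$$\int\Big(\frac{1+|z|}{|v-z|}\Big)^{1/2}\rho(v)\,dv\le C_0\qquad\text{for all }z .$$
For $p=1$, write $f=a\prod_j(v-z_j)$ with at most two factors. Every coefficient of $f$ is bounded by $|a|\prod_j(1+|z_j|)$. Hölder's inequality gives $\mathbb E|f|^{-1/4}\le C_0|f_*|^{-1/4}$ for each coefficient $f_*$.

For general $p$, fix a monomial whose coefficient has modulus $\|f\|$. Integrate the variables one at a time, keeping each time the coefficient of the power that occurs in this monomial. This yields $\mathbb E|f|^{-1/4}\le C_0^p\|f\|^{-1/4}$. Markov's inequality completes the proof. ∎

Write $x=(x_1,x')$ and $e=(1,0,\dots,0)$. The *initial set* of $B_r$ is
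$$Y_r=\{x\in B_r:\ x_1\le-r+1\ \text{ or }\ |x'|=r\},$$
where the second alternative is void for $d=1$. Given an energy $E$ and real data on $Y_r$, define $\varphi$ on $B_r\setminus Y_r$, layer by layer, by
$$\varphi(y)=\big(V(y-e)-E\big)\varphi(y-e)-\sum_{w\sim y-e,\ w\ne y}\varphi(w). \tag{4}$$
This is the eigenvalue equation at $y-e$. By induction, $\varphi(y)$ is a polynomial of degree at most one in each $V(w)$. It involves only sites with $w_1<y_1$ and $|w'-y'|<y_1-w_1$.

From now until the end of Section 4, the nonzero numbers $c_1,\dots,c_k$ are fixed.

**Lemma 3.2.** *Let $r\ge k+1$ and $0<\gamma\le1$. Let $E_1,\dots,E_k\in[-K-1,K+1]$ be deterministic numbers at mutual distances at least $\gamma$. Let $\varphi_i$ solve (4) at energy $E_i$ with deterministic data, and put*
$$f_x=\sum_ic_i\varphi_i(x+ke)^2.$$
*Let $X\subset B_{r-k-1}$ lie in one residue class modulo $(2k+1)\mathbb Z^d$. Then for all $\sigma,\tau>0$,*
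$$\mathbb P\Big\{\max_i|\varphi_i(x)|\ge\sigma\text{ and }|f_x|\le\tau\text{ for all }x\in X\Big\}\le\Big[C\Big(\frac{\tau}{\gamma^{k-1}\sigma^2}\Big)^{1/4}\Big]^{|X|},$$
*where $C$ does not depend on the data, the energies, $\gamma$ or $r$.*

*Proof.* Let $\mathcal F_s$ be generated by the $V(w)$ with $w_1<s$. Fix $x\in X$ and condition on $\mathcal F_{x_1}$. This fixes the numbers $\varphi_i(x)$. It makes $f_x$ a polynomial, of degree at most two in each variable, in the potential on
$$T_x=\{w:\ x_1\le w_1<x_1+k,\ |w'-x'|<k\}.$$
We claim that
$$\|f_x\|\ge C^{-1}\gamma^{k-1}\max_i\varphi_i(x)^2. \tag{5}$$

The coefficient of $V(x)$ in $\varphi_i(x+ke)$ is $\varphi_i(x)\,g_i(x+ke)$. Here $g_i$ vanishes on the layers up to $x_1$, equals $\delta_{x+e}$ on the next layer, and continues by (4) at energy $E_i$. Within $k$ layers its support does not reach $Y_r$. For $d=1$, $g_i(x+k)$ is the determinant $\det(h_{[x+1,x+k-1]}-E_i)$, of the kind considered in [12].

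In any dimension, set all the variables in $g_i(x+ke)$ equal to one number $v$. By (4) the result is $D(v-E_i)$, where $D$ is a monic polynomial of degree $k-1$ depending only on $k$ and $d$. Put $w_i=c_i\varphi_i(x)^2$. After this substitution, the coefficient of $V(x)^2$ in $f_x$ becomes
$$\sum_iw_iD(v-E_i)^2=\sum_{p=0}^{2k-2}\frac{(-1)^p}{p!}\,(D^2)^{(p)}(v)\,m_p,\qquad m_p=\sum_iw_iE_i^p .$$
Each coefficient of the left side is a sum of boundedly many coefficients of $f_x$. The polynomials $(D^2)^{(p)}$ are linearly independent. Hence $|m_p|\le C\|f_x\|$ for $0\le p\le2k-2$. Moreover,
$$w_i\prod_{j\ne i}(E_i-E_j)=\sum_lw_l\prod_{j\ne i}(E_l-E_j)$$
is a linear combination of $m_0,\dots,m_{k-1}$ with bounded coefficients. This proves (5).

By (5) and Lemma 3.1, the conditional probability of the event at $x$ is at most the expression in square brackets. The sets $T_x$, $x\in X$, are disjoint. So the events belonging to points of one layer $x_1=s$ are independent given $\mathcal F_s$. They are also $\mathcal F_{s+k}$-measurable, and the layers which meet $X$ are more than $k$ apart. Conditioning successively, from the last layer to the first, multiplies the bounds. ∎

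## 4. Linear independence of eigenfunction densities

The Cauchy data of an eigenfunction are random and depend on the whole potential. We shall take a union bound over a net of possible data. The cost is proportional to the size of the support on a boundary shell, whereas Lemma 3.2 gains from the support in the interior. First we move away from the boundary of $\Lambda$.

**Lemma 4.1.** *For every $R\in\mathbb N$ there are $L_0$ and $C$ with the following property. If $\Lambda$ is a cube of side at least $L_0$ and $\psi$ is a normalized eigenfunction of $h_\Lambda$, then there is a point $o$ with $B_R(o)\subset\Lambda$ and $|\psi(o)|\ge C^{-1}|\Lambda|^{-1/2}$.*

*Proof.* Let $u$ be a unit lattice vector with $x,x+u\in\Lambda$. The eigenvalue equation at $x+u$ provides a point $\tilde x\ne x$, equal or adjacent to $x+u$, with
$$|\psi(\tilde x)|\ge|\psi(x)|/(2K+2d).$$
The step from $x$ to $\tilde x$ advances by one or two in direction $u$. It changes each other coordinate by at most one.

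Start at a maximum point of $|\psi|$. For $j=1,\dots,d$ in turn, make $2^{d-j}R$ such steps along the $j$th axis, away from the nearer of the two faces perpendicular to it. The later stages change the $j$th coordinate by at most $2^{d-j}R-R$. For large $L_0$, the final point is therefore at distance at least $R$ from every face. ∎

**Proposition 4.2.** *There are $\beta\in(0,1]$, $C$ and $L_0$ such that for every cube $\Lambda$ of side at least $L_0$ and every $\delta\in(0,1)$,*
$$\mathbb P\Big\{\max_x\Big|\sum_ic_i\psi_{j_i}(x)^2\Big|\le\delta\text{ for some pairwise distinct }j_1,\dots,j_k\Big\}\le C|\Lambda|^2\delta^{\beta}.$$

*Proof.* Put $\eta^{-1}=8(2k+1)^{d+1}$. Choose an integer $J$ with $(1+\eta)^J>(2J(k+1)+1)^d$, and set
$$R=J(k+1),\qquad p_*=|B_R|+1,\qquad \tau_p=\delta^{(2k+2)^{-p}},\qquad\beta=(2k+2)^{-p_*}.$$
Thus $\delta=\tau_0<\tau_1<\dots<\tau_{p_*}=\delta^\beta$. We may assume that $|\Lambda|^2\delta^\beta$ is smaller than any prescribed constant, since otherwise the claim is trivial. By (2) we may also assume that all eigenvalue gaps exceed $\delta^\beta$.

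Suppose that the event occurs. Relabel the eigenfunctions involved as $\psi_1,\dots,\psi_k$, and put $\Psi(x)=\max_i|\psi_i(x)|$. By Lemma 4.1 there is $o$ with $B_R(o)\subset\Lambda$ and $\Psi(o)>\delta^\beta$. We use coordinates in which $o=0$.

*Choice of a level.* The function $\Psi$ takes fewer than $p_*$ values on $B_R$. So for some $p<p_*$ it takes no value in $(\tau_p,\tau_{p+1}]$. Put
$$\tau=\tau_p,\qquad\sigma=\tau_{p+1},\qquad S=\{x\in B_R:\Psi(x)>\sigma\}.$$
Then $0\in S$, and $\Psi\le\tau$ on $B_R\setminus S$. Also $\sigma^{k+1}=\tau^{1/2}$ and $\tau/\sigma\le\delta^\beta$.

*Choice of a radius.* There is $r\in\{k+1,2(k+1),\dots,R\}$ such that
$$s:=|S\cap(B_r\setminus B_{r-k-1})|\le\eta\,|S\cap B_{r-k-1}|. \tag{6}$$
Otherwise we would have $|S|\ge(1+\eta)^J>|B_R|$. The initial set $Y_r$ lies in the shell $B_r\setminus B_{r-k-1}$.

*Rounding.* Round the $k$ eigenvalues to $\tau\mathbb Z$. The rounded values are at least $\sigma/2$ apart. Round the values of the $\psi_i$ on $Y_r\cap S$ to $\tau\mathbb Z$, and replace them by zero on $Y_r\setminus S$. Let $\varphi_i$ solve (4) with the rounded energy and data.

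The function $\psi_i$ solves (4) with its exact energy and data. The recursion has boundedly many steps and bounded coefficients, and $|\psi_i|\le1$. Hence $|\varphi_i-\psi_i|\le C\tau$ on $B_r$. Since $\delta\le\tau$, it follows that
$$\max_i|\varphi_i(x)|\ge\sigma/2\quad\text{and}\quad|f_x|\le C\tau\qquad\text{for all }x\in S\cap B_{r-k-1}. \tag{7}$$
In particular $s\ge1$, because zero data would give $\varphi_i(0)=0$ for all $i$.

*Union bound.* There are at most $C|\Lambda|$ choices of $(o,p,S,r)$. Fix one which satisfies (6) with $s\ge1$. The number of possible rounded energies and data is at most
$$C\tau^{-k(s+1)}\le C\tau^{-2ks}.$$
By (6), some residue class modulo $(2k+1)\mathbb Z^d$ contains at least $8(2k+1)s$ points of $S\cap B_{r-k-1}$. Let $X$ be the set of these points.

For fixed energies and data, Lemma 3.2 bounds the probability of (7) by
$$\big[C(\tau/\sigma^{k+1})^{1/4}\big]^{|X|}=\big[C\tau^{1/8}\big]^{|X|}\le C'\tau^{(2k+1)s},$$
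where we used $|X|\le|B_R|$. Each choice of $(o,p,S,r)$ thus contributes at most $C\tau^s\le C\delta^\beta$. ∎

*Proof of Theorem 2.1.* We may assume $\varepsilon<1$. Fix $x\in\Lambda$ and the potential away from $x$. By Rellich's theorem, the eigenvalues can be labelled as real analytic functions $\lambda_j(v)$ of $v=V(x)$. Where the spectrum is simple, $\lambda_j'$ is the square of the corresponding eigenfunction at $x$.

For each $k$-tuple $\mathbf j$ of labels, put $F_{\mathbf j}=\sum_ic_i\lambda_{j_i}$. Then
$$\prod_{\mathbf j}\big(F_{\mathbf j}(v)-s\big)=\det\Big(\sum_ic_i\,h_\Lambda^{(i)}-s\Big),$$
where $h_\Lambda^{(i)}$ acts on the $i$th factor of $\ell^2(\Lambda)^{\otimes k}$. This is a polynomial in $v$ of degree at most $|\Lambda|^k$. It vanishes identically for only finitely many $s$. For all other $s$, there are at most $|\Lambda|^k$ pairs $(\mathbf j,v)$ with $F_{\mathbf j}(v)=s$.

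By the area formula, the set
$$\{v:\ |F_{\mathbf j}(v)-t|\le\varepsilon\text{ and }|F_{\mathbf j}'(v)|>\delta\text{ for some }\mathbf j\}$$
has Lebesgue measure at most $2\varepsilon|\Lambda|^k/\delta$. Outside the event of Proposition 4.2, every tuple of distinct labels has $|F'_{\mathbf j}|>\delta$ for some choice of $x$. Summing over $x$, we bound the probability in the theorem by
$$C|\Lambda|^2\delta^\beta+2\|\rho\|_\infty|\Lambda|^{k+1}\varepsilon/\delta .$$
For $\delta=\varepsilon^{1/2}$ this is at most $C|\Lambda|^{k+1}\varepsilon^{\beta/2}$. A probability does not exceed its $(k+1)$st root, so the theorem holds with $\alpha=\beta/(2k+2)$. ∎

## 5. Long-time localization

We assume (Loc) and treat both interacting models together.

For fermions, $[F,G]$ is the commutator and $\|F\|$ is the operator norm. For equation (3), put $a_x=q_x$, $a_x^*=\bar q_x$ and
$$H=\langle q,hq\rangle+\frac U2\sum_x|q_x|^4,\qquad [F,G]=\sum_x\big(\partial_{q_x}F\,\partial_{\bar q_x}G-\partial_{\bar q_x}F\,\partial_{q_x}G\big).$$
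In this case $\|F\|$ is the supremum over the unit ball of $\ell^2(\mathbb Z^d)$, and $F(t)$ is the composition of $F$ with the flow. In both models, every local polynomial $F$ satisfies
$$\|F(t)-F\|\le|t|\,\|[F,H]\|. \tag{8}$$

Given a cube $\Lambda$, define the modes $b_j=\sum_x\psi_j(x)a_x$ and their occupations $\nu_j=b_j^*b_j$. The *centre* $x_j$ of the $j$th mode is the lexicographically first maximum point of $|\psi_j|$.

**Proposition 5.1.** *For every $n\in\mathbb N$ there are $\theta,C>0$ with the following property. Let $0<|U|\le1$, $L=\lfloor|U|^{-\theta}\rfloor$ and $\Lambda=B_L$. Outside an event of probability at most $C|U|^\theta$,*
$$\sum_{j:\,|x_j|\le L/2}\ \sup_{|t|\le|U|^{-n}}\|\nu_j(t)-\nu_j\|\le C|U|^{1/2}.$$

*Proof.* We may assume that $|U|$ is small. Put $\ell=\lfloor\sqrt L\rfloor$. The numbers $\varepsilon\in(0,1)$ and $\theta$ will be chosen at the end. We work on the event where the following two conditions hold:

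(a) $|\sum_jm_jE_j|>\varepsilon$ for all integer vectors $m$ with $0<\sum_j|m_j|\le2n+2$;

(b) $|\psi_j(x)|\le e^{-\mu\ell/2}$ whenever $|x-x_j|>\ell$.

Condition (a) involves finitely many patterns of coefficients. By Theorem 2.1 it fails with probability at most $C|\Lambda|\varepsilon^{\alpha_1}$, for some $\alpha_1=\alpha_1(n)\in(0,1]$. Since $|\psi_j(x_j)|\ge|\Lambda|^{-1/2}$, (Loc) and Markov's inequality show that (b) fails with probability at most $A|\Lambda|^{5/2}e^{-\mu\ell/2}$.

*Monomials.* We use normally ordered monomials in the modes, with equally many starred and unstarred factors. The *diameter* of a monomial is that of its set of centres. For a linear combination $F$ of monomials, let $|F|_1\ge\|F\|$ be the sum of the moduli of its coefficients.

The bracket of two monomials vanishes unless they share a mode. Otherwise it is a sum of monomials in the modes of the two, of degree at most the sum of the degrees minus two. For bounded degrees, $|[F,G]|_1\le C|F|_1|G|_1$.

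Put $H_0=\sum_jE_j\nu_j$. Every monomial $F$ satisfies $[F,H_0]=(\sum_jm_jE_j)F$, where $m_j$ is the number of factors $b_j$ minus the number of factors $b_j^*$. Call $F$ *diagonal* if $m=0$. Diagonal monomials have zero bracket with every $\nu_j$.

Decompose
$$H=H_0+UW+H_\partial+H_{\rm out}.$$
Here $UW$ is the interaction inside $\Lambda$, $H_\partial$ consists of the terms joining $\Lambda$ to its complement, and $H_{\rm out}$ is the rest. Expand $W$ in the modes, and let $W'$ be the part formed by the monomials of diameter at most $2\ell+1$. Then $|W'|_1\le C|\Lambda|^5$, and (b) gives
$$|W-W'|_1\le C|\Lambda|^5e^{-\mu\ell/2}. \tag{9}$$

*Normal form.* Regard $U$ as a formal variable. We construct $\chi=\sum_{p=1}^nU^p\chi_p$ such that $e^{[\chi,\cdot]}(H_0+UW')$ is diagonal up to and including order $U^n$.

The coefficient of $U^p$ in this series is $[\chi_p,H_0]+F_p$. Here $F_p$ is a universal combination of iterated brackets of $\chi_1,\dots,\chi_{p-1}$ with $H_0$ or $W'$. Define $\chi_p$ by dividing each non-diagonal term of $-F_p$ by its frequency $\sum_jm_jE_j$. By induction, the monomials of $F_p$ and $\chi_p$ have degree at most $2p+2$ and diameter at most $p(2\ell+1)$. So every division is permitted by (a).

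Let $I_j=\sum_{p=0}^nU^pI_{j,p}$ be the truncation of $e^{-[\chi,\cdot]}\nu_j$ at order $n$, so that $I_{j,0}=\nu_j$. The map $e^{-[\chi,\cdot]}$ preserves brackets of formal series. Therefore $[I_j,H_0+UW']$ has no terms of order at most $n$. This gives the polynomial identity
$$[I_j,H_0+UW']=U^{n+1}[I_{j,n},W']. \tag{10}$$
All centres occurring in $I_j$ lie within distance $n(2\ell+1)$ of $x_j$. The construction uses boundedly many brackets and divisions. Hence there is $N=N(n)\ge1$ such that for all $j$ and $p$,
$$|I_{j,p}|_1+|[I_{j,n},W']|_1\le C|\Lambda|^{-1}(|\Lambda|/\varepsilon)^N. \tag{11}$$

*Parameters.* Choose $\varepsilon=|U|^{1/(4N)}$ and $\theta=\alpha_1/(8Nd)$. Then $|\Lambda|\le C\varepsilon^{-\alpha_1/2}$. The right side of (11) is thus at most $C|\Lambda|^{-1}|U|^{-1/2}$, and $e^{-\mu\ell/2}$ is smaller than every power of $|U|$. Conditions (a) and (b) hold outside an event of probability at most $C|U|^\theta$.

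*Conclusion.* Let $|x_j|\le L/2$. We have $[I_j,H_{\rm out}]=0$. For small $|U|$, every mode occurring in $I_j$ is centred at distance greater than $\ell$ from the layer $|x|=L$. Each of the $O(|\Lambda|)$ terms of $H_\partial$ involves only one site of $\Lambda$, and this site lies in that layer. So (b) and the Leibniz rule give
$$\|[I_j,H_\partial]\|\le C|\Lambda|\,|I_j|_1\,e^{-\mu\ell/2}.$$
Together with (9)–(11), this yields
$$\|I_j-\nu_j\|\le C|\Lambda|^{-1}|U|^{1/2},\qquad\|[I_j,H]\|\le C|\Lambda|^{-1}|U|^{n+1/2}.$$
Apply (8) to $I_j$ and sum over $j$. ∎

To pass from modes to sites, let $\Pi_Q$ be the projection onto the span of the $\psi_j$ with $x_j\in Q$. Since $\psi_j(x)^2\le|\psi_j(x)\psi_j(x_j)|$, (Loc) gives
$$\mathbb E\|\Pi_Q\delta_x\|\le\Big(\sum_{y\in Q}Ae^{-\mu|x-y|}\Big)^{1/2}\le Ce^{-\mu\operatorname{dist}(x,Q)/4}. \tag{12}$$
In the next two proofs, $\theta$, $L$ and $\Lambda$ are those of Proposition 5.1. We assume that $|U|$ is small, since otherwise the bounds are trivial.

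*Proof of Theorem 2.2.* First let $Q$ be a rectangular box with sides at most $R\le L/2$. By translation invariance we may assume $0\in Q$. The second quantization of a finite-rank operator has norm at most the trace norm of that operator. Since $1_Q-\Pi_Q=\Pi_{\Lambda\setminus Q}1_Q-\Pi_Q1_{Q^c}$, we obtain
$$\Big\|N_Q-\sum_{x_j\in Q}\nu_j\Big\|\le\sum_{x\in Q}\|\Pi_{\Lambda\setminus Q}\delta_x\|+\sum_{x\notin Q}\|\Pi_Q\delta_x\|.$$
By (12), the right side has expectation at most $CR^{d-1}$.

Apply Proposition 5.1, and use the bound $\|N_Q(t)-N_Q\|\le|Q|$ on its exceptional event. This gives
$$\mathbb E\sup_{|t|\le|U|^{-n}}\|N_Q(t)-N_Q\|\le C\big(R^{d-1}+|U|^\theta R^d\big).$$
A cube of side $R>L/2$ is a disjoint union of at most $C(R/L)^d$ boxes with sides at most $L/2$. Adding their bounds gives $CR^d(L^{-1}+|U|^\theta)\le C'|U|^\theta R^d$. ∎

*Proof of Theorem 2.3.* Take $\alpha=\min(\theta/2,1/4)$, so that $R\le L/4$. Let $\Pi=\Pi_{B_{2R}}$, regarded as an operator on $\ell^2(\mathbb Z^d)$. Then $\|\Pi q\|^2=\sum_{|x_j|\le2R}\nu_j$, and $\|q(t)\|$ is constant. Outside the exceptional event of Proposition 5.1, it follows that
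$$\|(1-\Pi)q(t)\|\le\|(1-\Pi)q_0\|+C|U|^{1/4}\qquad\text{for }|t|\le|U|^{-n}.$$
Consequently
$$\|1_{|x|>3R}\,q(t)\|\le\|1_{|x|>R}\,q_0\|+\|(1-\Pi)1_{B_R}\|+\|1_{|x|>3R}\,\Pi\|+C|U|^{1/4}.$$
By (12), the two operator norms have expectation at most $Ce^{-R/C}$. On the exceptional event the left side is at most one. ∎

## 6. Decorrelation of distinct energies

Here Lemma 3.1 is applied directly to the determinants that arise from Schur complements. We may assume $|E|,|E'|\le K+1$. Put $z=E+i\varepsilon$ and $z'=E'+i\varepsilon$.

For a finite set $\Gamma\ni x$, let $\mathcal N$ be the set of neighbours of $x$ in $\Gamma$. The Schur complement formula reads
$$G_\Gamma(z;x,x)^{-1}=V(x)-\Sigma_\Gamma(z;x),\qquad\Sigma_\Gamma(z;x)=z+\sum_{u,u'\in\mathcal N}G_{\Gamma\setminus\{x\}}(z;u,u').$$
We use the a priori bound of Aizenman and Molchanov [2]: $\mathbb E|G_\Gamma(z;u,u')|^{1/2}\le C$, uniformly in $\Gamma$, $u$, $u'$ and nonreal $z$. It implies $\mathbb P\{|\Sigma_\Gamma(z;x)|>T\}\le CT^{-1/2}$ for $T\ge1$.

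**Lemma 6.1.** *Uniformly in $\Gamma$, $x$, $\varepsilon$ and $\tau>0$,*
$$\mathbb P\{|\Sigma_\Gamma(z;x)-\Sigma_\Gamma(z';x)|\le\tau\}\le C\tau^{1/(16d)}.$$

*Proof.* We may assume $\tau\le1$. The restriction of $G_{\Gamma\setminus\{x\}}(z)$ to $\mathcal N$ equals $(V_{\mathcal N}-B(z))^{-1}$. Here $V_{\mathcal N}$ is the diagonal matrix of the potential on $\mathcal N$, and $B(z)$ is independent of it. The entries of $B(z)-z$ are sums of boundedly many entries of $G_{\Gamma\setminus(\mathcal N\cup\{x\})}(z)$. So $\|B(z)\|+\|B(z')\|\le T$ outside an event of probability at most $CT^{-1/2}$.

By Cramer's rule,
$$f=\big(\Sigma_\Gamma(z;x)-\Sigma_\Gamma(z';x)\big)\det(V_{\mathcal N}-B(z))\det(V_{\mathcal N}-B(z'))$$
is a polynomial of degree at most two in each $V(u)$, $u\in\mathcal N$. The coefficient of $\prod_uV(u)^2$ is $E-E'$. If the bound on $B$ holds and the event in the lemma occurs, then $|f|\le C\tau T^{4d}$. Lemma 3.1 therefore bounds the probability by $C(\tau T^{4d})^{1/4}+CT^{-1/2}$. Take $T=\tau^{-1/(8d)}$. ∎

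*Proof of Theorem 2.4.* Put $\eta=2\varepsilon|\Lambda|$. We may assume $\eta\le1$. Suppose that an eigenvalue lies within $\varepsilon$ of $E$. At a maximum point $x$ of its eigenfunction, $\operatorname{Im}G_\Lambda(z;x,x)\ge1/\eta$. The same applies at $E'$. It thus suffices to prove that, for all $x,y\in\Lambda$, the event
$$|V(x)-\Sigma_\Lambda(z;x)|\le\eta,\qquad|V(y)-\Sigma_\Lambda(z';y)|\le\eta \tag{13}$$
has probability at most $C\eta^{1+1/(64d)}$.

Given all the other variables, the first inequality in (13) has probability at most $2\|\rho\|_\infty\eta$. So it is enough to show that (13) implies an event which does not involve $V(x)$ and has probability at most $C\eta^{1/(64d)}$. For $x=y$ this follows from Lemma 6.1.

Let $x\ne y$, and write $u=V(x)$ and $v=V(y)$. The restriction of $G_\Lambda(z)$ to $\{x,y\}$ is the inverse of
$$\begin{pmatrix}u-a&w\\ w&v-b\end{pmatrix},\qquad a=\Sigma_{\Lambda\setminus\{y\}}(z;x),\quad b=\Sigma_{\Lambda\setminus\{x\}}(z;y).$$
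The numbers $a,b,w$ do not depend on $u$ or $v$. Denote the corresponding numbers at $z'$ by $a',b',w'$. Then (13) gives
$$|(u-a)(v-b)-w^2|\le\eta|v-b|,\qquad|(u-a')(v-b')-w'^2|\le\eta|u-a'|.$$

Outside an event of probability at most $C\eta^{1/(64d)}$, which involves neither $u$ nor $v$, we have
$$|a-a'|>\eta^{1/4},\qquad|a'|,\ |b|,\ |b'|\le\eta^{-1/8}.$$
In that case, eliminating $u$ from the two inequalities yields
$$\big|(a'-a)(v-b)(v-b')-w^2(v-b')+w'^2(v-b)\big|\le C\eta^{3/4}.$$
The polynomial in $v$ on the left has leading coefficient $a'-a$. By Lemma 3.1, this inequality has conditional probability at most $C\eta^{1/8}$. It does not involve $u$, so the proof is complete. ∎

*Proof of Corollary 2.5.* Let $L$ be the side of $\Lambda$, and fix $0<\vartheta<1/(192d)$. Divide $\Lambda$ into boxes $\Lambda_p$ with sides comparable to $L^\vartheta$. Let $\xi^i_p$ be the eigenvalue process of $h_{\Lambda_p}$, centred at $E^{(i)}$ and rescaled by $|\Lambda|$.

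Minami [20] proves the following at a regular energy, for any $\vartheta\in(0,1)$. The $i$th process of the corollary differs from $\sum_p\xi_p^i$, on each compactly supported continuous test function, by a quantity tending to zero in probability. Moreover, for every bounded interval $J$,
$$\max_p\mathbb P\{\xi_p^i(J)\ge1\}\to0,\qquad\sum_p\mathbb P\{\xi_p^i(J)\ge1\}\to\varrho(E^{(i)})|J|,\qquad\sum_p\mathbb P\{\xi_p^i(J)\ge2\}\to0 .$$
For $i\ne i'$, Theorem 2.4 adds
$$\sum_p\mathbb P\{\xi^i_p(J)\ge1,\ \xi^{i'}_p(J)\ge1\}\le C_J\,L^{3d\vartheta}L^{-1/64}\to0 .$$

Regard $(\xi_p^1,\dots,\xi_p^m)$ as one point process on the disjoint union of $m$ real lines. These processes are independent for different $p$. By the limit theorem for superpositions of null arrays [8], their sum converges to a Poisson process on that union. Its restrictions to the $m$ lines are independent. ∎
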